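\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,bm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\gen}{\mathscr L}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\pbf}{\mathbf p}
\newcommand{\xbf}{\mathbf x}
\newcommand{\lbf}{\bm\lambda}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
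\allowdisplaybreaks

\title[Exact multi-time large deviations in the SSEP]{Exact multi-time large deviations for the current and the tagged particle in the SSEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the joint large deviations, at any number of times, of the current and of the tagged particle in the symmetric simple exclusion process started from a two-sided Bernoulli measure. The limiting cumulant generating function is real analytic and is read off from a closed system of quadratic Wiener--Hopf equations in one variable. This extends the one-time solutions of Derrida and Gerschenfeld and of Imamura, Mallick and Sasamoto, and gives sample path large deviations with exact rate functions.
\end{abstract}

\maketitle

\section{Introduction}

In the symmetric simple exclusion process (SSEP), particles on $\Z$ try to jump to each neighboring site at rate $1/2$, and jumps to occupied sites are suppressed. The particles keep their order, so the process is the basic model of single-file diffusion. Its two classical observables are the position $X(t)$ of a tagged particle and the net current $J(t)$ through a bond. Neither is a Markov process, and their one-time laws do not determine the laws of their trajectories.

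The trajectories are well understood in the Gaussian regime. In equilibrium, Arratia \cite{Arr} found Gaussian fluctuations of order $t^{1/4}$. Peligrad and Sethuraman \cite{PS} showed that $X(N^2\cdot)/\sqrt N$ and $J(N^2\cdot)/\sqrt N$ converge to fractional Brownian motions of Hurst index $1/4$. Xue and Zhao \cite{XZ}, extending their one-time result \cite{XZ0}, proved that the same Gaussian processes govern sample path deviations of size $a_N$ when $\sqrt{N\log N}\ll a_N\ll N$.

Deviations of size $N$ are not Gaussian, and exact results on them have concerned a single time. Sethuraman and Varadhan \cite{SV} proved one-time large deviation principles (LDP) with variational rate functions. For initial densities $\rho_-$ and $\rho_+$ on the two sides of the origin, Derrida and Gerschenfeld \cite{DG} obtained
\begin{equation}\label{DG}
\lim_{N\to\infty}\frac1N\log\E e^{\lambda J(N^2t)}=\frac t{2\pi}\int_\R\log\big(1+\omega e^{-tk^2/2}\big)\,dk,
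\end{equation}
where $\omega=\rho_-(1-\rho_+)(e^\lambda-1)+\rho_+(1-\rho_-)(e^{-\lambda}-1)$. Imamura, Mallick and Sasamoto \cite{IMS} extended this formula to the height function at one arbitrary space-time point, and so found the rate function of $X(t)$.

The aim of this paper is to solve the same problem at an arbitrary number of times. For the current at times $0=t_0<t_1<\dots<t_n$, and for parameters close to equilibrium, the answer reads
\begin{equation}\label{intro}
\lim_{N\to\infty}\frac1N\log\E\exp\Big\{\sum_{j=1}^n\lambda_jJ(N^2t_j)\Big\}
=\sum_{j=1}^n\frac{t_j-t_{j-1}}{2\pi}\int_\R\log\big(1+\omega_j(k)e^{-(t_j-t_{j-1})k^2/2}\big)\,dk .
\end{equation}
The constant $\omega$ has become a family of functions $\omega_j$, determined by finitely many quadratic equations in the single variable $k$. Theorem \ref{thm:main} gives this system, allows arbitrary positions, and provides a form of \eqref{intro} valid for all real parameters. It also shows that the limit is real analytic, so that there is no dynamical phase transition. Theorems \ref{thm:current} and \ref{thm:tagged} then give the exponential cost of a whole trajectory of the current or of the tagged particle.

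The proof works directly with the particle system. We write the generating function as a matrix element of the Heisenberg spin chain and use stable polynomials to show that it has no complex zeros near the real parameters. This gives analyticity and decay of correlations. A localized version of the zero-free property gives spatial decay and local equilibrium. With these estimates, the exact conservation law for the monodromy operator of the chain passes to the limit and becomes the closed system. An algebraic identity then integrates the mean tilted currents and produces \eqref{intro}.

We comment on the sense in which the solution is exact. For $n\ge2$ the system is nonlinear, and we do not claim an elementary expression for its solution. The relevant solution is singled out by analyticity in the parameters. Its Taylor coefficients, and hence the limits of all joint cumulants, follow from an explicit recursion. Deterministic initial configurations are not treated.

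\subsection{Related literature}
The variational theory of large deviations for the SSEP goes back to Kipnis, Olla and Varadhan \cite{KOV} and is known in physics as macroscopic fluctuation theory. Multi-time statistics have been studied within that theory by Krapivsky, Mallick and Sadhu \cite{KMS}, who computed two-time covariances, and recently in \cite{CSJS}. Sadhu and Derrida \cite{SD} solved the multi-time problem for Brownian point particles, which is the low density limit. To the best of our knowledge, no solution at positive density was known for two or more times, even at a heuristic level.

For one time, Grabsch et al.\ \cite{GPRIB} discovered a closed Wiener--Hopf equation for the optimal profile, and Mallick, Moriya and Sasamoto \cite{MMS} derived it from the macroscopic equations by inverse scattering. Grabsch, Rizkallah and B\'enichou \cite{GRB} treated two currents at the same time. These papers, written at a physical level of rigor, are the closest to ours. The idea of solving a large deviation problem through scattering data comes from \cite{KLD,BSM,MMS}; for the weak noise KPZ equation it was made rigorous by Tsai \cite{Tsai}. The link between exclusion processes and classical spin chains appears in \cite{TKL}; see also \cite{Can,GS}.

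We use the stability theorem of Borcea, Br\"and\'en and Liggett \cite{BBL}, a commutation relation of Sutherland's type \cite{Sut}, and the standard Jost solutions and gauge transformation of the classical Heisenberg magnet \cite{FT}. The facts needed from these sources are reproved below.

\subsection{Notation}
Let $\Wcal$ be the Wiener algebra of functions
\[f(k)=f(\infty)+\int_\R e^{iky}\check f(y)\,dy,\qquad k\in\R,\quad \check f\in L^1(\R),\]
with norm $|f(\infty)|+\|\check f\|_1$. We call $\check f$ the kernel of $f$. The subalgebra $\Wcal^\pm$ consists of the functions whose kernel is supported on the half-line $\R_\pm$. Note that $\Wcal^+\cap\Wcal^-=\CC$. We put $\kappa=-ik$ and $\sigma=\diag(1,0)$. Positive constants $c,C$ may change from line to line and never depend on $N$.

\subsection{Outline of the paper}
Section \ref{sec:results} contains the model and the results. Section \ref{sec:prelim} proves the estimates on the spin chain, and Section \ref{sec:formula} proves Theorem \ref{thm:main}. Exponential tightness is established in Section \ref{sec:tight}, and Theorems \ref{thm:current} and \ref{thm:tagged} are proved in Section \ref{sec:proofs}. Three calculations are postponed to Appendix \ref{sec:calc}.

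\section{Model and results}\label{sec:results}

\subsection{Model}
The SSEP $(\eta_t)$ is the Markov process on $\{0,1\}^\Z$ with generator
\[\gen f(\eta)=\frac12\sum_{x}\big\{f(\eta^{x,x+1})-f(\eta)\big\},\]
where $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. Under $\P$, the variables $\eta_0(x)$ are independent, with mean $\rho_-\in(0,1)$ for $x<0$ and $\rho_+\in(0,1)$ for $x\ge0$. Let $J(t)$ be the net number of particles that cross from $-1$ to $0$ during $[0,t]$. The height function is defined by
\[h(0,t)=J(t),\qquad h(x,t)-h(x+1,t)=\eta_t(x).\]

\subsection{The multi-time generating function}
Fix points $\pbf=((x_j,t_j))_{j=1}^n$ with $x_j\in\R$ and $0<t_1<\dots<t_n$, and put $x_0=t_0=0$. For $\lbf\in\R^n$, let
\[Z_N=\E\exp\Big\{\sum_{j=1}^n\lambda_j\,h(\lceil Nx_j\rceil,N^2t_j)\Big\}.\]
The parameter is $\theta=(\lbf,\rho_-,\rho_+)\in\Theta=\R^n\times(0,1)^2$, and we call $(\bm0,\rho,\rho)$ an \emph{equilibrium point}. For $1\le j\le n$, define
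\[\tau_j=t_j-t_{j-1},\qquad \xi_j=x_j-x_{j-1},\qquad \Lambda_j=\lambda_j+\dots+\lambda_n,\qquad E_j(k)=e^{i\xi_jk-\tau_jk^2/2}.\]
Set $\lambda_0=-\Lambda_1$ and
\[G_j=\diag(1,e^{\Lambda_j}),\qquad D_j=\diag(1,E_j),\qquad V_\pm=\begin{pmatrix}1-\rho_\pm&-1\\ \rho_\pm&1\end{pmatrix}.\]

The unknowns of the closed system are $2\times2$ matrix functions $L_j(k)$ and $R_j(k)$, $0\le j\le n$.
\begin{itemize}
\item[(S1)] The first column of $L_j$ and the first row of $R_j$ have entries in $\Wcal^+$. The second column of $L_j$ and the second row of $R_j$ have entries in $\Wcal^-$. Moreover,
\[\det L_j=\det R_j=1,\qquad L_j(0)=V_-,\qquad R_j(0)=V_+^{-1}.\]
\item[(S2)] For $1\le j\le n$,
\[R_jG_jL_j=D_j\,R_{j-1}G_jL_{j-1}\,D_j^{-1}.\]
\item[(S3)] The first column of $L_0$, the second row of $R_0$, the second column of $L_n$ and the first row of $R_n$ do not depend on $k$.
\end{itemize}
For a solution, we name the entries in (S2) by
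\begin{equation}\label{entries}
\widetilde M_j:=R_{j-1}G_jL_{j-1}=\begin{pmatrix}a_j&E_jc_j\\ b_j&d_j\end{pmatrix},\qquad
M_j:=R_jG_jL_j=\begin{pmatrix}a_j&c_j\\ E_jb_j&d_j\end{pmatrix}.
\end{equation}
Then $a_j\in\Wcal^+$, $d_j\in\Wcal^-$ and
\begin{equation}\label{det}
e^{-\Lambda_j}a_jd_j=1+\omega_jE_j,\qquad\text{where }\omega_j=e^{-\Lambda_j}b_jc_j .
\end{equation}

\begin{theorem}\label{thm:main}
\begin{enumerate}[(i)]
\item There is exactly one family of solutions of {\rm(S1)--(S3)} that is real analytic in $\theta\in\Theta$, with values in $\Wcal$, and is constant in $k$ at the equilibrium points. For this family, $a_j(\infty)>0$ and $\check a_j$ is continuous on $[0,\infty)$.
\item For every $\theta\in\Theta$, the limit $F_\pbf(\lbf)=\lim_{N\to\infty}N^{-1}\log Z_N$ exists. It is real analytic in $\theta$, and
\begin{equation}\label{main}
F_\pbf(\lbf)=\sum_{j=1}^n\Big\{\tau_j\,\frac{\check a_j(0)}{a_j(\infty)}-\xi_j\log a_j(\infty)\Big\}.
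\end{equation}
\item Near the equilibrium points, with $\ell_j=\log(1+\omega_jE_j)$,
\begin{equation}\label{mainlog}
F_\pbf(\lbf)=\sum_{j=1}^n\Big\{\frac{\tau_j}{2\pi}\int_\R\ell_j(k)\,dk-\xi_j\int_{-\infty}^0\check\ell_j(y)\,dy+\xi_j\log\big(1-\rho_++\rho_+e^{-\Lambda_j}\big)\Big\}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
By {\rm(S3)}, the functions $b_1=e^{\Lambda_1}\rho_-(1-\rho_+)-\rho_+(1-\rho_-)$ and $c_n=e^{\Lambda_n}-1$ are constants. For $n=1$ nothing remains to be solved: $\omega_1=\omega$, and \eqref{mainlog} gives \eqref{DG} and the formula of \cite{IMS}. For $n=2$ only the pair $(L_1,R_1)$ is needed. It is determined, as an analytic family, by {\rm(S1)} and the two scalar equations
\[(R_1G_1L_1)_{21}=b_1E_1,\qquad (R_1G_2L_1)_{12}=c_2E_2.\]
\end{remark}

\begin{remark}
The proof shows that the convergence in (ii) is uniform for $\lbf$ in a complex neighborhood of the origin. Hence every joint cumulant of the heights, divided by $N$, converges to the corresponding derivative of $F_\pbf$. The linearized system is triangular (see Section \ref{sec:formula}), so each Taylor coefficient is obtained from the Gaussians $E_j$ by finitely many products and restrictions of kernels to half-lines. For instance, if $\rho_\pm=\rho$ and all $x_j=0$, the first step gives
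\[\omega_jE_j=-\rho(1-\rho)\sum_{0\le i<j\le l\le n}\lambda_i\lambda_l\,e^{-(t_l-t_i)k^2/2}+O(|\lbf|^3),\]
the sum being over $i$ and $l$. Thus $F_\pbf=-(2\pi)^{-1/2}\rho(1-\rho)\sum_{0\le i<l\le n}\lambda_i\lambda_l\sqrt{t_l-t_i}+O(|\lbf|^3)$. This quadratic form is that of the fractional Brownian motion in \cite{PS,XZ}.
\end{remark}

\subsection{LDP for the current}
Fix $T>0$. For a continuous $f:[0,T]\to\R$ with $f(0)=0$, let
\[\Ical_{cur}(f)=\sup\Big\{\sum_{j=1}^n\lambda_jf(t_j)-F_\pbf(\lbf)\Big\},\]
where the supremum is over $n\ge1$, $\lbf\in\R^n$ and $\pbf=((0,t_j))_{j=1}^n$ with $0<t_1<\dots<t_n\le T$. For all other c\`adl\`ag $f$, let $\Ical_{cur}(f)=\infty$.

\begin{theorem}\label{thm:current}
The processes $\{N^{-1}J(N^2t):0\le t\le T\}$ satisfy the LDP in the Skorohod space $\mathcal D([0,T],\R)$ with speed $N$ and good rate function $\Ical_{cur}$.
\end{theorem}

\subsection{LDP for the tagged particle}
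Let $\P^*=\P(\,\cdot\mid\eta_0(0)=1)$, and let $X(t)$ be the position of the particle that starts at the origin. For a continuous $\gamma:[0,T]\to\R$ with $\gamma(0)=0$, let
\[\Ical_{tag}(\gamma)=\sup\{-F_\pbf(\lbf)\},\]
where the supremum is as above, but with $\pbf=((\gamma(t_j),t_j))_{j=1}^n$.

\begin{theorem}\label{thm:tagged}
\begin{enumerate}[(i)]
\item For $0<t_1<\dots<t_n$, the vectors $(N^{-1}X(N^2t_j))_{j=1}^n$ satisfy the LDP under $\P^*$ with speed $N$ and good rate function $(x_1,\dots,x_n)\mapsto-\inf_{\lbf}F_\pbf(\lbf)$.
\item For every continuous $\gamma$ with $\gamma(0)=0$,
\[\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\P^*\Big(\sup_{0\le t\le T}\big|N^{-1}X(N^2t)-\gamma(t)\big|<\delta\Big)=-\Ical_{tag}(\gamma),\]
and the same holds with $\liminf$ in place of $\limsup$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:void}
There is a reason for the local form of (ii). When $\rho_-=\rho_+$, the function $\Ical_{tag}$ is bounded on every uniformly bounded set of such paths, because an interval of length of order $N$ can be kept empty at cost $e^{-CN}$ (Appendix \ref{app:void}). Its level sets are therefore not all compact, in contrast with the moderate deviation regime of \cite{XZ}.
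\end{remark}

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Stirring and the spin chain}
In the stirring construction, each bond exchanges the contents of its endpoints at rate $1/2$. We call the trajectory of the content of a site a \emph{line}. Let $\mathcal N$ be the number of lines that are to the left of the bond $(x-1,x)$ at time $s$ and to its right at time $t$. Equally many lines cross in the other direction, so $|h(x,t)-h(x,s)|\le\mathcal N$.

\begin{lemma}\label{lem:cross}
On $\Z$ or on any finite interval, $\log\E e^{A\mathcal N}\le CA^2(1+\sqrt{t-s})$ for all $A\ge1$.
\end{lemma}

\begin{proof}
Put $w=1+\sqrt{t-s}$. A line at distance $m$ from the bond crosses with probability at most $Ce^{-m/w}$. By \cite[Proposition VIII.1.7]{Lig}, the probability that several given lines all end in a given set is at most the product of the individual probabilities. Expanding $e^{A\mathcal N}$ in powers of $e^A-1$, we get $\log\E e^{A\mathcal N}\le\sum_{m\ge0}\log(1+Ce^{A-m/w})\le CA^2w$.
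\end{proof}

In this section and the next one, the process runs on an arbitrary finite interval $\BB=\BB_N\supset[-N^2,N^2]$ with closed ends. This is enough. Indeed, for fixed $N$, the stirring construction and dominated convergence show that $Z_N$ tends to its value on $\Z$ as $\BB\uparrow\Z$, locally uniformly in $\lbf\in\CC^n$.

We regard measures on $\{0,1\}^\BB$ as vectors in $(\CC^2)^{\otimes\BB}$, the first basis vector of $\CC^2$ being the empty state. Let $\Pi_{xy}$ exchange the factors $x$ and $y$, so that $\gen=\frac12\sum_x(\Pi_{x,x+1}-1)$. Write $A^{(x)}$ for a matrix $A$ acting on the factor $x$. Put
\[\alpha_\pm=(1-\rho_\pm,\rho_\pm)^{\mathsf T},\qquad\beta=(1,1),\qquad P_\pm=\alpha_\pm\beta=V_\pm\sigma V_\pm^{-1},\qquad \mathsf G_j=\prod_{x\ge Nx_j}\diag(1,e^{\lambda_j})^{(x)}.\]
Since $h(x,t)=\sum_{y\ge x}\eta_t(y)-\sum_{y\ge0}\eta_0(y)$, we have
\begin{equation}\label{chain}
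Z_N=\beta^{\otimes\BB}\;\mathsf G_n\,e^{N^2\tau_n\gen}\,\mathsf G_{n-1}\cdots\mathsf G_1\,e^{N^2\tau_1\gen}\,\mathsf G_0\;\Big(\bigotimes_{x<0}\alpha_-\otimes\bigotimes_{x\ge0}\alpha_+\Big).
\end{equation}
This defines $Z_N$ for complex $\theta$. Given the stirring, each line contributes an independent factor
\[1-\rho_\pm+\rho_\pm\exp\Big\{\sum_{j=0}^n\lambda_j\mathbf 1\{\text{the line is in }[Nx_j,\infty)\text{ at time }N^2t_j\}\Big\}.\]
The factor equals $1$ unless two consecutive indicators differ. Lemma \ref{lem:cross} and H\"older's inequality therefore give, locally uniformly in complex $\theta$,
\begin{equation}\label{upper}
|Z_N|\le e^{CN}.
\end{equation}

For an operator $\mathsf A$ and $t\in[t_{j-1},t_j]$, replace the factor $e^{N^2\tau_j\gen}$ in \eqref{chain} by $e^{N^2(t_j-t)\gen}\mathsf Ae^{N^2(t-t_{j-1})\gen}$ and divide by $Z_N$. We denote the result by $\br{\mathsf A}_{j,t}$, or simply by $\br{\mathsf A}$. A \emph{monomial of degree $m$} is a product of $m$ matrices of norm at most one acting on distinct sites.

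\subsection{Absence of zeros}
Identify a vector $\psi$ with the multi-affine polynomial $\psi(z)=\big(\bigotimes_x(1,z_x)\big)\psi$. For a closed disc $\DD\subset\CC$, call $\psi$ \emph{$\DD$-stable} if it has no zero in $\DD^\BB$. We say \emph{$r$-stable} when $\DD=\{|z|\le r\}$. We use two elementary facts. First, a one-site matrix $A$ acts by a M\"obius substitution, because
\begin{equation}\label{mobius}
(1,z)A=(A_{11}+zA_{21})\Big(1,\frac{A_{12}+zA_{22}}{A_{11}+zA_{21}}\Big).
\end{equation}
Second, if $g=\sum_Sg_S\prod_{i\in S}z_i$ has no zero in $\{|z_i|\le r_i\ \forall i\}$, then
\begin{equation}\label{coef}
|g_S|\prod_{i\in S}r_i\le|g(0)|.
\end{equation}
To see this, put $z_i=r_i\zeta$ for $i\in S$ and $z_i=0$ otherwise, and consider the product of the roots in $\zeta$.

\begin{lemma}[Borcea, Br\"and\'en and Liggett \cite{BBL}]\label{lem:BBL}
The operators $1-p+p\Pi_{xy}$, $0\le p\le1$, and $e^{t\gen}$, $t\ge0$, preserve $\DD$-stability.
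\end{lemma}

\begin{proof}
We may work in a slightly larger open disc. Freeze all variables other than $z_x,z_y$ to get a polynomial $g$. We must show that $g(z,w)/g(w,z)$ is never negative. After a M\"obius change of variable, the disc is the unit disc and $w=-z$. Write $g(\zeta,-\zeta)=g(0)(1-u\zeta)(1-v\zeta)$ with $|u|,|v|\le1$. The ratio is then $\frac{1-uz}{1+uz}\cdot\frac{1-vz}{1+vz}$, a product of two numbers with positive real part. The claim for the invertible operator $e^{t\gen}$ follows from Trotter's formula and Hurwitz's theorem.
\end{proof}

\begin{lemma}\label{lem:global}
Every compact convex set $\mathcal K\subset\Theta$ has a bounded convex complex neighborhood $\Ucal$, independent of $N$, on which $Z_N\ne0$. Uniformly in $\theta\in\Ucal$, $j$ and $t$, for every monomial $\mathsf A$ of degree $m$ and every matrix $B$ with $\|B\|\le1$,
\begin{equation}\label{cluster}
|\br{\mathsf A}|\le C^m,\qquad\sum_y\big|\br{B^{(y)}\mathsf A}-\br{B^{(y)}}\br{\mathsf A}\big|\le C^{m+1},
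\end{equation}
where $y$ runs over the sites on which $\mathsf A$ does not act.
\end{lemma}

\begin{proof}
Every compact subset of the open right half-plane lies in the interior of a closed disc contained in that half-plane. So we can choose such discs $\DD_0,\dots,\DD_{n+2}$, with $1\in\DD_{n+2}$, such that $\DD_{i+1}$ and $e^{\lambda_j}\DD_{i+1}$ lie in the interior of $\DD_i$ for all $i,j$ and all $\theta\in\mathcal K$. By compactness and \eqref{mobius}, there are $\Ucal$ and $\varepsilon>0$ with the following properties for $\theta\in\Ucal$. The initial vector in \eqref{chain} is $\DD_0$-stable. Each $\mathsf G_j$, and each product $\prod_x(1+A_x)^{(x)}$ with $\|A_x\|\le\varepsilon$, maps $\DD_i$-stable vectors to $\DD_{i+1}$-stable vectors. Since $\beta^{\otimes\BB}$ is evaluation at $z\equiv1$, Lemma \ref{lem:BBL} shows that $Z_N\ne0$ and $\br{\prod_x(1+A_x)^{(x)}}\ne0$.

By \eqref{coef}, the holomorphic function
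\[\Phi(s)=\Big\langle\mathsf A\prod_y(1+s_yB)^{(y)}\Big\rangle\Big/\Big\langle\prod_y(1+s_yB)^{(y)}\Big\rangle\]
is bounded by $\varepsilon^{-m}$ on $\{|s_y|\le\varepsilon\ \forall y\}$. Taking $s=0$ gives the first bound. Cauchy's estimate along a line $s_y=\zeta e^{i\varphi_y}$, with suitable phases, gives $\sum_y|\partial_{s_y}\Phi(0)|\le\varepsilon^{-m-1}$. This is the second bound.
\end{proof}

\subsection{Spatial decay and local equilibrium}
We need a localized version of Lemma \ref{lem:BBL}. Let $\xbf$ consist of one or two sites. An \emph{$r$-section} of $\psi$ at $\xbf$ is a polynomial $g$ in the variables at $\xbf$, obtained by fixing all other variables in $\{|z|\le r\}$. For a linear form $\phi$ on such polynomials, put
\[U(\psi,\xbf)=\max\big\{|\phi(g)|^2/|g(0)|^2:\ g\text{ is an $r$-section of $\psi$ at }\xbf\big\}.\]
For one site, $\phi$ is arbitrary. For two sites, we always take $\phi(g)=g_{\{1\}}-g_{\{2\}}$.

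\begin{lemma}\label{lem:sub}
Let $\xbf_t$ be the positions of the lines started from $\xbf$. Let $\mathcal T_t$ be the time they spend at adjacent sites during $[0,t]$, with $\mathcal T_t=0$ for one line. If $\psi$ is $3r$-stable, then
\[U(e^{t\gen}\psi,\xbf)\le2\,\E\big[e^{-2\mathcal T_t}\,U(\psi,\xbf_t)\big].\]
\end{lemma}

\begin{proof}
By scaling, take $r=1$. Let $Q(g)=|g(0)|^2-\sum_{S\ne\emptyset}|g_S|^2$. By \eqref{coef}, the sections of a $3$-stable vector satisfy $\frac12|g(0)|^2\le Q(g)\le|g(0)|^2$. Define $W$ like $U$, with $Q(g)$ in the denominator. Let $e$ be a bond and $\psi'=(1-p)\psi+p\Pi_e\psi$, which is again $3$-stable. There are three cases.

\emph{Case 1: $e$ is disjoint from $\xbf$.} We claim that $W(\psi',\xbf)\le W(\psi,\xbf)$. The set
\[\mathcal E=\{g:\ g(0)=1,\ |\phi(g)|^2\le W(\psi,\xbf)Q(g)\}\]
is closed and convex, and contains all normalized sections of $\psi$. Suppose that a normalized section $g'$ of $\psi'$ lies outside $\mathcal E$. By separation, some complex linear form vanishes at $g'$ and nowhere on $\mathcal E$. Applied to the sections of $\psi$, this form gives a $1$-stable polynomial in the remaining variables. Its image under $1-p+p\Pi_e$ has a zero in the unit polydisc, contradicting Lemma \ref{lem:BBL}.

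\emph{Case 2: $e=\{y,y'\}$ with $y\in\xbf$ and $y'\notin\xbf$.} Let $\xbf'$ be $\xbf$ with $y$ replaced by $y'$. A section of $\psi'$ with $z_{y'}=w$ equals $(1-p)g_1+pg_2$, where $g_1$ and $g_2$ are sections of $\psi$ at $\xbf$ and $\xbf'$ that agree when $z_y=w$. So $g_1-g_2$ is divisible by $z_y-w$. Its constant term is then $-w$ times its coefficient of $z_y$, whence $Q(g_1-g_2)\le0$. Thus $Q$ is concave on the segment $[g_1,g_2]$. The function $(u,q)\mapsto|u|^2/q$ is convex and decreasing in $q>0$, so $|\phi|^2/Q$ is convex on the segment. Hence
\[W(\psi',\xbf)\le(1-p)W(\psi,\xbf)+pW(\psi,\xbf').\]

\emph{Case 3: $e=\xbf$.} Here $\phi(g)$ is multiplied by $1-2p$ and $Q(g)$ does not decrease. Hence $W(\psi',\xbf)\le(1-2p)^2W(\psi,\xbf)$.

Finally, $e^{s(\Pi_e-1)/2}=1-p+p\Pi_e$ with $1-2p=e^{-s}$. Trotter's formula gives $W(e^{t\gen}\psi,\xbf)\le\E[e^{-2\mathcal T_t}W(\psi,\xbf_t)]$, and $U\le W\le2U$.
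\end{proof}

\begin{lemma}\label{lem:local}
Every equilibrium point is the center of a complex ball $\Ucal_0$ on which the following estimates hold uniformly.
\begin{enumerate}[(a)]
\item Let $P=P_-$ if $x<0$, and $P=G_j^{-1}P_+G_j$ if $x\ge0$. If $\|B\|\le1$ and $\mathsf A$ is a monomial of degree $m$ not acting on $x$, then
\[\big|\br{B^{(x)}\mathsf A}_{j,t}-\tr(BP)\br{\mathsf A}_{j,t}\big|\le C^{m+1}\exp\big(-c\min\{x^2/N^2,|x|\}\big).\]
\item For every interval $I\subset\R$ of length $\delta$,
\[\limsup_{N\to\infty}\ \max_{x\ne y\in NI}\big|\br{\Pi_{xy}}_{j,t_j}-1\big|\le C\sqrt\delta.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the common value of $V_\pm$ at the equilibrium point, and change the basis by $V$ at every site. This does not affect $\gen$. In \eqref{chain}, the covector becomes evaluation at $z=0$. Absorbing $V^{-1}V_\pm$ into $\mathsf G_0$, we may take the initial vector to be the polynomial $1$. Each $\mathsf G_i$ now acts by one matrix on the sites $x<Nx_i$ and by another on the remaining sites. These matrices are close to the identity if $\Ucal_0$ is small.

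By \eqref{mobius}, we may assume that each $\mathsf G_i$, and each product $\prod_x(1+A_x)^{(x)}$ with $\|A_x\|\le\varepsilon$, maps $r$-stable vectors to $r/2$-stable vectors for $2^{-n}\le r\le6$. The vector $\psi$ on which an insertion in the $j$-th time interval acts is then $3r$-stable, with $r=2^{1-j}$. We use this $r$ to define $U$.

Let $\mathsf B$ act on the sites $\xbf$ by $g\mapsto\phi(g)w$, with $w$ bounded, and let $\mathsf A=\prod_iA_i^{(y_i)}$ be a monomial of degree $m$ on other sites. We claim that
\begin{equation}\label{insert}
|\br{\mathsf B\mathsf A}|\le C^{m+1}\sqrt{U(\psi,\xbf)}.
\end{equation}
By \eqref{coef}, every section satisfies $|g|\ge\frac29|g(0)|$ on the polydisc of radius $r$. So $(1+s\mathsf B)\psi$ is $r$-stable when $|s|\sqrt{U(\psi,\xbf)}\le c$. It follows that $\br{(1+s\mathsf B)\prod_i(1+s_iA_i)^{(y_i)}}\ne0$ for such $s$ and $|s_i|\le c$. Now \eqref{coef} gives \eqref{insert}.

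(a) Take $x<0$; the other case is symmetric. Let $v_i$ be the image of $(1,0)^{\mathsf T}$ under the matrices that $\mathsf G_0,\dots,\mathsf G_i$ apply on the left part of $\BB$. Between $\mathsf G_i$ and $\mathsf G_{i+1}$, use the form $\phi(g)=\det(v_i,g)$. Just after $\mathsf G_0$, the value of $U$ at a site $y$ is at most $C\mathbf 1\{y\ge0\}$. By \eqref{mobius}, a section at $y$ after $\mathsf G_i$ is a multiple of the image, under the matrix at $y$, of a section before $\mathsf G_i$. So $\mathsf G_i$ replaces $U$ by at most $CU+C\mathbf 1\{y\ge Nx_i\}$. By Lemma \ref{lem:sub}, $U(\psi,x)$ is at most $C$ times the probability that a line from $x$ reaches $[N\min_ix_i,\infty)$ within time $N^2t_n$. This is at most $C\exp(-c\min\{x^2/N^2,|x|\})$.

In the new basis, $1-P$ has rank one and annihilates $v_{j-1}$. Thus \eqref{insert} applies to every matrix $B'(1-P)$. The transpose of \eqref{chain} has the same structure with time reversed, so the same bound holds for every matrix $(1-P)B''$. Finally, $B_0=B-\tr(BP)$ satisfies $PB_0P=0$, so $B_0=B_0(1-P)+(1-P)B_0P$.

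(b) The operator $1-\Pi_{xy}$ acts by $g\mapsto\phi(g)(z_1-z_2)$, and $U\le C$ at time $t_{j-1}$. By \eqref{insert} and Lemma \ref{lem:sub},
\[|\br{1-\Pi_{xy}}_{j,t_j}|^2\le C\,\E\exp(-2\mathcal T_{N^2\tau_j}).\]
With probability tending to one, the two lines do not reach the ends of $\BB$. Their distance is then a simple random walk reflected at $1$. It reaches $1$ before time $N^2\tau_j/2$ with probability at least $1-C\delta-o(1)$, and the time it spends there afterwards tends to infinity in probability.
\end{proof}

\section{Exact formula for the generating function}\label{sec:formula}

In this section we prove Theorem \ref{thm:main}. Fix an equilibrium point $\theta_0$ and a compact convex set $\mathcal K\subset\Theta$ containing it. Take $\Ucal_0\subset\Ucal$ as in Lemmas \ref{lem:global} and \ref{lem:local}. We shrink $\Ucal_0$ when needed, and write $V$ for the value of $V_\pm$ at $\theta_0$.

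\subsection{Passing to the limit}
Let $P$ be a matrix function on $\R$ such that $P-P_\pm$ is integrable on $\R_\pm$. Let $\Psi(y,y')$ be the propagator of $\partial_y\Psi=\kappa P(y)\Psi$. For real $k$, the \emph{Jost matrices} of $P$ are
\begin{equation}\label{jost}
L=\lim_{y\to-\infty}\Psi(0,y)V_-e^{\kappa y\sigma},\qquad R=\lim_{y\to+\infty}e^{-\kappa y\sigma}V_+^{-1}\Psi(y,0).
\end{equation}
Since $e^{\kappa y\sigma}$ is bounded, they are given by convergent Dyson series in $P-P_\pm$. In particular, for fixed $k$ they are holomorphic in $\rho_\pm$ and in $P-P_\pm\in L^1$. Also $L(0)=V_-$ and $R(0)=V_+^{-1}$.

Introduce an auxiliary factor $\CC^2$, labeled $*$. Then $\br{\Pi_{*x}}$ is a $2\times2$ matrix, characterized by $\br{B^{(x)}}=\tr(B\br{\Pi_{*x}})$. For $i\in\{j-1,j\}$ and $x=\lceil Nx_i\rceil+\lfloor Ny\rfloor$, put
\[P_i^N(y)=\begin{cases}\br{\Pi_{*x}}_{j,t_i}&\text{if }y<0,\\ G_j\br{\Pi_{*x}}_{j,t_i}G_j^{-1}&\text{if }y\ge0.\end{cases}\]
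Moving $\Pi_{*x}$ through $\mathsf G_i$ shows that the choices $j=i$ and $j=i+1$ give the same function. Extend $P_i^N$ by $P_\pm$ outside $\BB$.

By \eqref{cluster}, these functions are uniformly bounded and holomorphic in $\theta\in\Ucal$. By Montel's theorem and a diagonal argument, every subsequence has a further subsequence along which $P_i^N\to P_i$ weakly-$*$ in $L^\infty(\R)$, for all $i$ and all $\theta\in\Ucal$. The limits are bounded and holomorphic in $\theta$. We fix such a subsequence. On $\Ucal_0$, Lemma \ref{lem:local}(a) gives
\begin{equation}\label{tails}
\|P_i^N(y)-P_\pm\|\le Ce^{-c|y|},\qquad\|P_i(y)-P_\pm\|\le Ce^{-cy^2},\qquad y\in\R_\pm.
\end{equation}
Differentiating \eqref{chain}, we find on $\Ucal_0$ that
\begin{equation}\label{grad}
\frac1N\,\partial_{\lambda_j}\log Z_N\longrightarrow\mu_j-\mu_0,\qquad\text{where }\mu_j=\int_0^\infty(P_j(y)-P_+)_{22}\,dy-\rho_+x_j.
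\end{equation}

\begin{proposition}\label{prop:limit}
Let $\theta\in\Ucal_0$. Then $P_i(y)$ is a projection of rank one for almost every $y$. The Jost matrices $L_i,R_i$ of $P_i$ satisfy {\rm(S2)} and {\rm(S3)} for all real $k$.
\end{proposition}

\begin{proof}
\emph{Step 1: the end times.} At time $t_0$, the vector to the right of the insertion is a tensor product. Hence $P_0(y)$ has trace one and range $\CC\alpha_\pm$ on $\R_\pm$. At time $t_n$, the covector to the left is a tensor product, so both rows of $P_n(y)$ are multiples of $\beta$, and the trace is again one. By \eqref{jost}, this gives (S3).

\emph{Step 2: rank one.} We always have $\tr P_i=1$. Let $i\ge1$, and let $\bar P$ be the average of $P_i$ over an interval of length $\delta$ not containing $0$. By \eqref{cluster},
\[\sum_{y\ne x}\big|\br{\Pi_{xy}}-\tr(\br{\Pi_{*x}}\br{\Pi_{*y}})\big|\le C.\]
Averaging over $x,y$ and using Lemma \ref{lem:local}(b), we get $|\tr\bar P^2-1|\le C\sqrt\delta$. Thus $\tr P_i^2=1$ at Lebesgue points, and so $\det P_i=0$.

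\emph{Step 3: the conservation law.} Fix $k$ and $j$. Let $K=(\log N)^{2/3}$ and $u=\lfloor NK\rfloor$. Then $e^{CK}=N^{o(1)}$, while $e^{-cK^2}$ decays faster than any power of $N$. Put
\[\mathsf L_x=1+\frac\kappa N\Pi_{*x},\qquad\mathsf T=\mathsf L_u\mathsf L_{u-1}\cdots\mathsf L_{-u},\qquad\mathsf T^\circ=\mathsf L_{u-1}\cdots\mathsf L_{-u+1}.\]
When such a product is expanded into monomials, the factors $C^m$ in Lemmas \ref{lem:global} and \ref{lem:local} sum to at most $(1+C/N)^{2u+1}\le e^{CK}$. The multiplication rules for transpositions give
\[[\Pi_{x,x+1},\mathsf L_{x+1}\mathsf L_x]=\frac{\kappa^2}{N^2}(\Pi_{*,x+1}-\Pi_{*x})=\frac\kappa N(\mathsf L_{x+1}-\mathsf L_x).\]
Hence the sum over the bonds inside $[-u,u]$ telescopes:
\[\sum_{x=-u}^{u-1}[\Pi_{x,x+1},\mathsf T]=\frac{\kappa^2}{N^2}\big(\Pi_{*u}\mathsf T^\circ-\mathsf T^\circ\Pi_{*,-u}\big).\]
The only other bonds that do not commute with $\mathsf T$ are the two bonds leaving $[-u,u]$. Apply Lemma \ref{lem:local}(a) to both endpoints of such a bond. Up to an error $O(e^{CK-cK^2})$, the commutator is traced over these two sites against $P\otimes P$. This trace vanishes, because the transposition commutes with $P\otimes P$.

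Now $\partial_t\br{\mathsf T}_{j,t}=-N^2\br{[\gen,\mathsf T]}_{j,t}$ and $\br{\mathsf T^\circ}=\br{\mathsf T}+O(e^{CK}/N)$. Using Lemma \ref{lem:local}(a) at $\pm u$, we obtain, uniformly in $t$,
\[\partial_t\br{\mathsf T}=-\frac{\kappa^2}2\big(G_j^{-1}P_+G_j\br{\mathsf T}-\br{\mathsf T}P_-\big)+o(1).\]
So the matrix $Y(t)=V_+^{-1}G_j\br{\mathsf T}_{j,t}V_-$ satisfies
\begin{equation}\label{evolve}
Y(t_j)=e^{-\kappa^2\tau_j\sigma/2}\,Y(t_{j-1})\,e^{\kappa^2\tau_j\sigma/2}+o(1).
\end{equation}

\emph{Step 4: factorization.} Let $\mathsf T_x=\mathsf L_x\cdots\mathsf L_{-u}$. Then
\[\br{\mathsf T_x}=\br{\mathsf L_x}\br{\mathsf T_{x-1}}+\frac\kappa N\Delta_x,\qquad\Delta_x=\br{\Pi_{*x}\mathsf T_{x-1}}-\br{\Pi_{*x}}\br{\mathsf T_{x-1}}.\]
Expand $\mathsf T_{x-1}$ into monomials and, for each monomial, sum over $x$ by \eqref{cluster}. This gives $\sum_x\|\Delta_x\|\le Ce^{CK}$. Therefore
\[\br{\mathsf T}=\br{\mathsf L_u}\cdots\br{\mathsf L_{-u}}+O(e^{CK}/N).\]
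With an error of the same order, we may replace each $\br{\mathsf L_x}$ by $\exp(\kappa\br{\Pi_{*x}}/N)$. By weak convergence and \eqref{tails}, each iterated integral in the Dyson series of $P_i^N$ converges to that of $P_i$, and the series are uniformly summable. Thus, for $i\in\{j-1,j\}$,
\[Y(t_i)=e^{\kappa(K-x_i)\sigma}\,R_iG_jL_i\,e^{\kappa(K+x_i)\sigma}+o(1).\]
Insert this into \eqref{evolve}. Since $E_j=e^{-\kappa\xi_j+\kappa^2\tau_j/2}$, we obtain (S2).
\end{proof}

\subsection{Regularity near equilibrium}
So far the $P_i$ are only measurable, which does not place their Jost matrices in $\Wcal$. We now construct a smooth solution and show that it coincides with the $P_i$.

Let $\Omega=\left(\begin{smallmatrix}0&v\\u&0\end{smallmatrix}\right)$ be integrable on $\R$. On each half-line, solve $\partial_y\mathcal V=\mathcal V\Omega$ with $\mathcal V(\pm\infty)=V_\pm$, and put $P^\Omega=\mathcal V\sigma\mathcal V^{-1}$. The substitution $\Psi=\mathcal Ve^{\kappa y\sigma}S$ turns $\partial_y\Psi=\kappa P^\Omega\Psi$ into
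\[\partial_yS=-\begin{pmatrix}0&e^{iky}v(y)\\ e^{-iky}u(y)&0\end{pmatrix}S.\]
Let $S_-(k)$ and $S_+(k)$ be the propagators of this equation from $-\infty$ to $0$ and from $0$ to $\infty$. They have determinant one, and the Jost matrices of $P^\Omega$ are
\begin{equation}\label{LR}
L=V_-S_-(0)^{-1}S_-(k),\qquad R=S_+(k)S_+(0)^{-1}V_+^{-1}.
\end{equation}
Each nonzero entry of the $m$-th Dyson term of $S_\pm$ is, up to sign, of the form
\begin{equation}\label{dyson}
\int_{0<s_1<\dots<s_m}w_1(s_1)\cdots w_m(s_m)\,e^{\pm ik(s_m-s_{m-1}+s_{m-2}-\cdots)}\,ds,
\end{equation}
where each $w_i$ is one of $u(\pm\,\cdot)$, $v(\pm\,\cdot)$. The sign in the exponent is $+$ in the first column of $S_-$ and in the first row of $S_+$, and it is $-$ in the other entries. The alternating sum lies in $[0,s_m]$. Hence \eqref{LR} satisfies (S1), and $\Omega\mapsto(L,R)$ is holomorphic from $L^1$ to $\Wcal$.

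Let $\Sigma=\{y\in\CC:\operatorname{dist}(y,\R_+)<1\}$. Let $\mathcal H$ be the Banach space of holomorphic functions on $\Sigma$ with norm $\sup(1+|y|)^2|w(y)|<\infty$. Call a function $w$ on $\R$ \emph{regular} if both $y\mapsto w(y)$ and $y\mapsto w(-y)$, $y>0$, extend to elements of $\mathcal H$. Let $\mathcal A\cong\CC\oplus\mathcal H\oplus\mathcal H$ be the space of $f\in\Wcal$ with regular kernel. The next lemma is proved in Appendix \ref{app:algebra}.

\begin{lemma}\label{lem:algebra}
The space $\mathcal A$ contains the $E_j$ and is an algebra with continuous multiplication. For small regular $\Omega$, the entries of $S_\pm$ belong to $\mathcal A$ and depend holomorphically on $\Omega$.
\end{lemma}

\begin{proposition}\label{prop:regular}
For $\theta\in\Ucal_0$ we have $P_i=P^{\Omega_i}$ almost everywhere, where $\Omega_i$ is regular, is holomorphic in $\theta$, and vanishes at $\theta_0$.
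\end{proposition}

\begin{proof}
With $M_j=R_jG_jL_j$ and $\widetilde M_j=R_{j-1}G_jL_{j-1}$, conditions (S2) and (S3) imply
\begin{equation}\label{reduced}
\begin{aligned}
(\widetilde M_1)_{21}-(\widetilde M_1)_{21}(0)&=0,&\qquad (M_j)_{21}-E_j(\widetilde M_j)_{21}&=0,\\
(M_n)_{12}-(M_n)_{12}(0)&=0,&\qquad(\widetilde M_j)_{12}-E_j(M_j)_{12}&=0,
\end{aligned}\qquad 1\le j\le n.
\end{equation}
Linearize at $\theta_0$ around the constant solution $L_i=V$, $R_i=V^{-1}$. Let $\mathsf b_i$ and $\mathsf c_i$ be the variations of $(R_iL_i)_{21}$ and $(R_iL_i)_{12}$; they vanish at $k=0$. The variations of the left sides of \eqref{reduced} are
\begin{equation}\label{triangular}
\mathsf b_0,\qquad\mathsf b_j-E_j\mathsf b_{j-1},\qquad\mathsf c_n,\qquad\mathsf c_{j-1}-E_j\mathsf c_j .
\end{equation}
This is an invertible triangular transformation of $(\mathsf b_i,\mathsf c_i)_{i=0}^n$.

Now regard \eqref{reduced} as an equation for regular $\Omega_0,\dots,\Omega_n$, through \eqref{LR}. By Lemma \ref{lem:algebra}, the left sides are holomorphic with values in $\mathcal A_0=\{f\in\mathcal A:f(0)=0\}$. To first order,
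\[\mathsf b_i=-\int_\R(e^{-iky}-1)u_i(y)\,dy,\qquad\mathsf c_i=-\int_\R(e^{iky}-1)v_i(y)\,dy.\]
These are isomorphisms from the regular functions onto $\mathcal A_0$. The implicit function theorem gives a holomorphic solution $\Omega_i(\theta)$ with $\Omega_i(\theta_0)=0$.

It remains to compare $P_i$ with $P^{\Omega_i}$. Restrict to a complex line $\theta=\theta_0+s\theta_1$. After subtracting $P_\pm$, both families are holomorphic in $s$ with values in $L^1\cap L^\infty$, and both vanish at $s=0$. Suppose that they differ, and write
\[P_i-P^{\Omega_i}=s^mVW_iV^{-1}+O(s^{m+1}),\]
where the $W_i$ are not all zero. Both families consist of projections, so $W_i=\sigma W_i+W_i\sigma$. Thus $W_i$ is off-diagonal. The two values of $R_iL_i$ differ by
\[s^m\kappa\int_\R e^{-\kappa y\sigma}W_i(y)e^{\kappa y\sigma}\,dy+O(s^{m+1}).\]
Both families satisfy \eqref{reduced} for each real $k$. By \eqref{triangular}, the Fourier transforms of the entries of the $W_i$ vanish for all $k\neq0$. This is a contradiction.
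\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\emph{Step 1: existence for all parameters.} We propagate regularity from $\Ucal_0$ to $\Ucal$. By repeated use of the three circles theorem, each compact $\mathcal K'\subset\Ucal$ admits $\vartheta>0$ such that
\begin{equation}\label{circles}
\sup_{\mathcal K'}|f|\le\big(\sup_{\Ucal_0}|f|\big)^\vartheta\big(\sup_\Ucal|f|\big)^{1-\vartheta}
\end{equation}
for all bounded holomorphic $f$ on $\Ucal$. Expand $P_i-P_\pm$ in the orthonormal Legendre polynomials of an interval $\pm[s,s+1]$, $s\ge0$. The $m$-th coefficient is holomorphic and uniformly bounded on $\Ucal$. On $\Ucal_0$ it is $O(e^{-cs^2})$ by \eqref{tails}. It is also $O(e^{-cm})$ there, because Proposition \ref{prop:regular} provides a bounded holomorphic extension of $P_i(\pm\,\cdot)$ to $\Sigma$. By \eqref{circles}, it is $O(e^{-c(m+s^2)})$ on $\mathcal K'$.

Consequently, $P_i$ is smooth on each closed half-line, and $P_i-P_\pm$ and $\partial_yP_i$ are $O(e^{-cy^2})$, locally uniformly on $\Ucal$. By analytic continuation, $P_i$ is a projection of rank one. On each half-line, solve
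\[\partial_y\mathcal V=[\partial_yP_i,P_i]\,\mathcal V,\qquad\mathcal V(\pm\infty)=V_\pm.\]
Differentiating $P_i^2=P_i$ shows that $\mathcal V^{-1}P_i\mathcal V$ is constant, hence equal to $\sigma$, and that $\Omega_i=\mathcal V^{-1}\partial_y\mathcal V$ is off-diagonal. Thus $P_i=P^{\Omega_i}$ on all of $\Ucal$, where $\Omega_i$ is continuous on each closed half-line, has Gaussian decay, and is holomorphic in $\theta$.

By \eqref{LR}, the Jost matrices satisfy (S1) and are holomorphic with values in $\Wcal$. They satisfy (S2) and (S3) by analytic continuation. The kernel of \eqref{dyson} at distance $y$ from the origin is bounded by $\sup_{s\ge y}|w_m(s)|\,\|\Omega_i\|_1^{m-1}/(m-1)!$, and it is continuous on its closed half-line by \eqref{kernel}. So all kernels have Gaussian decay, and $\check a_j$ is continuous on $[0,\infty)$, with $\check a_j(0)$ holomorphic in $\theta$.

Letting $k\to\infty$ in \eqref{det} shows that $a_j(\infty)\ne0$. For real $\theta$ the $P_i$ are real, so $a_j(\infty)$ is real. It equals $1$ at $\theta_0$, so it is positive. At every equilibrium point $P_i^N\equiv P_\pm$, so the solution is constant there. The $P_i$ are determined near $\theta_0$ by Proposition \ref{prop:regular}. Hence they depend neither on the subsequence nor on $\mathcal K$, and we obtain a family on all of $\Theta$.

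\emph{Step 2: uniqueness.} Take two analytic families that are constant in $k$ at $\theta_0$. On a line through $\theta_0$, let $(Vl_i,r_iV^{-1})_{i=0}^n$ be the first nonzero Taylor coefficient of their difference. Then $l_i(0)=r_i(0)=0$. The determinant conditions give $\tr l_i=\tr r_i=0$, and \eqref{triangular} gives $(l_i+r_i)_{21}=(l_i+r_i)_{12}=0$. Each of these four relations says that an element of $\Wcal^+$ and an element of $\Wcal^-$ add up to zero. Both are therefore constant, and hence zero. So $l_i=r_i=0$, a contradiction. This proves (i).

\emph{Step 3: the formula.} Let $\Phi$ be the right side of \eqref{main}. In Appendix \ref{app:trace} we show that, near $\theta_0$, the function $\Phi$ equals the right side of \eqref{mainlog}, vanishes at $\lbf=\bm0$, and satisfies
\begin{equation}\label{trace}
\partial_{\lambda_j}\Phi=\mu_j-\mu_0 .
\end{equation}
By Lemma \ref{lem:global}, $N^{-1}\log Z_N$ has a holomorphic branch on $\Ucal$ that vanishes at $\lbf=\bm0$. Its real part is bounded above by \eqref{upper}, so these functions form a locally bounded family. By \eqref{grad} and \eqref{trace}, every limit point equals $\Phi$ near $\theta_0$. Hence the whole sequence converges locally uniformly on $\Ucal$. Since $\Phi$ is real analytic on $\Theta$, the limit equals $\Phi$ on $\mathcal K$. This proves (ii) and (iii).\qed

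\section{Exponential tightness}\label{sec:tight}

We return to the process on $\Z$. Let $h^N$ equal $N^{-1}h(Nx,N^2t)$ on the grid $N^{-1}\Z\times N^{-2}\Z_+$, and extend it by bilinear interpolation. Let $\mathcal C$ be the space of continuous functions on $\R\times[0,T]$ with the topology of locally uniform convergence. Call a sequence of events \emph{negligible} if $N^{-1}$ times the logarithm of their probabilities tends to $-\infty$.

\begin{lemma}\label{lem:tight}
The sequence $h^N$ is exponentially tight in $\mathcal C$ at speed $N$. Moreover, for all $A,\varepsilon>0$, the following events are negligible:
\[\Big\{\sup_{|x|\le A,\ t\le T}\big|h^N(x,t)-N^{-1}h(\lceil Nx\rceil,N^2t)\big|>\varepsilon\Big\}.\]
\end{lemma}

\begin{proof}
The height is $1$-Lipschitz in space, and $h(x,\cdot)$ changes only when the bond $(x-1,x)$ rings. A given bond rings $\varepsilon N$ times in a given time interval of bounded length with probability at most $e^{-cN\log N}$, for large $N$. A union bound proves the second claim.

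Fix $x$ and let $2^m\le N^2$. Lemma \ref{lem:cross}, with $A=2^{m/4}$, gives
\[\P\Big(\big|h(\lceil Nx\rceil,N^2(t+2^{-m}))-h(\lceil Nx\rceil,N^2t)\big|>2^{-m/8}N\Big)\le\exp\{-N(2^{m/8}-C)\}.\]
Sum over the dyadic intervals of all levels $m\ge m_0$ with $2^m\le N^2$. Shorter time increments are controlled by the first paragraph. Since $\sum_m2^{-m/8}<\infty$ and $m_0$ is arbitrary, chaining gives
\[\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\P\Big(\sup_{|t-s|\le\delta}|h^N(x,t)-h^N(x,s)|>\varepsilon\Big)=-\infty.\]
As $h^N$ is $1$-Lipschitz in $x$ and $h^N(0,0)=0$, exponential tightness follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Proof of Theorems \ref{thm:current} and \ref{thm:tagged}}\label{sec:proofs}

We first state two lemmas and deduce the theorems from them. Let $F_\pbf^*$ be the Legendre transform of $F_\pbf$, and write $H(\pbf)=(H(x_j,t_j))_{j=1}^n$.

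\begin{lemma}\label{lem:height}
The sequence $h^N$ satisfies the LDP in $\mathcal C$ with speed $N$ and a convex good rate function $\Ical$. If $\Gamma\subset\R\times(0,T]$ contains at most one point at each time, then for every $f:\Gamma\to\R$,
\begin{equation}\label{contraction}
\inf\{\Ical(H):H=f\text{ on }\Gamma\}=\sup_{\pbf\subset\Gamma}F_\pbf^*(f(\pbf)).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:steer}
For every continuous $\gamma$ with $\gamma(0)=0$ and every $\delta>0$, there is $H_1\in\mathcal C$ with $\Ical(H_1)<\infty$ and
\begin{equation}\label{strict}
H_1(\gamma(t)-\delta,t)>0>H_1(\gamma(t)+\delta,t),\qquad0\le t\le T.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:current} and \ref{thm:tagged}]
Every $H$ with $\Ical(H)<\infty$ is nonincreasing in $x$ and vanishes at $(0,0)$, since $h^N$ has these properties. Theorem \ref{thm:current} follows from Lemma \ref{lem:tight}, the contraction principle for $H\mapsto H(0,\cdot)$, and \eqref{contraction} with $\Gamma=\{0\}\times(0,T]$.

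In the stirring construction, changing $\eta_0(0)$ changes $h$ by at most one. Hence Lemmas \ref{lem:tight} and \ref{lem:height} also hold under $\P^*$. Since the particles keep their order,
\begin{equation}\label{order}
h(X(t),t)=0,\qquad\text{and}\qquad X(t)\ge x\iff h(x,t)\ge0.
\end{equation}
Let $S$ be $[0,T]$ or a finite subset of $(0,T]$. Put
\[I=\inf\{\Ical(H):H(\gamma(t),t)=0\text{ for }t\in S\},\qquad B_\delta=\Big\{\sup_{t\in S}|N^{-1}X(N^2t)-\gamma(t)|<\delta\Big\}.\]
By \eqref{contraction}, $I$ is the rate claimed in Theorem \ref{thm:tagged}.

Outside a negligible event, $B_\delta$ implies $|h^N(\gamma(t),t)|\le2\delta$ on $S$. This is a closed condition and $\Ical$ is good. Therefore $\lim_{\delta\to0}\limsup_NN^{-1}\log\P^*(B_\delta)\le-I$.

For the lower bound, suppose that $I<\infty$ and let $H_0$ be a minimizer. As $H_0$ is nonincreasing in $x$, the function $H_\varepsilon=(1-\varepsilon)H_0+\varepsilon H_1$ satisfies the inequalities \eqref{strict} on $S$ for $0<\varepsilon<1$. If $h^N$ lies in a small neighborhood of $H_\varepsilon$, then by \eqref{order} the event $B_{2\delta}$ occurs, outside a negligible event. By convexity,
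\[\liminf_{N\to\infty}\frac1N\log\P^*(B_{2\delta})\ge-\Ical(H_\varepsilon)\ge-(1-\varepsilon)I-\varepsilon\Ical(H_1).\]
Letting $\varepsilon\to0$ proves (ii), and proves the weak LDP in (i).

Finally, if $X(N^2t)\ge AN$ with $A\in\mathbb N$, then at least $\sum_{0\le x<AN}\eta_0(x)$ lines have crossed the bond $(AN-1,AN)$. By Lemma \ref{lem:cross} and Hoeffding's inequality, this has probability at most $e^{CN-cAN}$. The left tail is treated in the same way. This gives exponential tightness in (i), and hence the full LDP.
\end{proof}

\subsection{Proof of Lemma \ref{lem:height}}
By Theorem \ref{thm:main}, $F_\pbf$ is finite and differentiable on $\R^n$. The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} and Lemma \ref{lem:tight} give the LDP for $h^N(\pbf)$ with rate function $F_\pbf^*$. An exponentially tight sequence in a metric space has a subsequence that satisfies an LDP with a good rate function \cite[Theorem 3.7]{FK}. Let $\Ical$ be such a rate function for a subsequence of $h^N$. By contraction,
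\[F_\pbf^*(y)=\inf\{\Ical(H):H(\pbf)=y\}.\]
This gives ``$\ge$'' in \eqref{contraction}. If the right side of \eqref{contraction} equals $r<\infty$, then the compact sets $\{H:\Ical(H)\le r,\ H(\pbf)=f(\pbf)\}$, $\pbf\subset\Gamma$, have the finite intersection property. This gives ``$\le$''.

Taking $\Gamma$ dense, we obtain $\Ical(H)=\sup_{\pbf\subset\Gamma}F_\pbf^*(H(\pbf))$. So $\Ical$ is convex and does not depend on the subsequence, and the whole sequence satisfies the LDP.\qed

\subsection{Proof of Lemma \ref{lem:steer}}
We drive the particles by a weak field that varies slowly in space, and use the relative entropy method \cite[Chapter 6]{KL}. We work on $\BB=[-N^2,N^2]$, where Section \ref{sec:formula} gives the same limit $F_\pbf$.

Put $\rho=\rho_-$ and $A=1+\delta+\sup|\gamma|$. Choose a smooth $\tilde\gamma$ with $\tilde\gamma(0)=0$ and $|\tilde\gamma-\gamma|<\delta/2$. Let $\varphi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $\varrho$ be smooth and monotone, equal to $\rho_-$ on $(-\infty,2]$ and to $\rho_+$ on $[3,\infty)$. For $K>2A$, let $\nu$ be the product measure with densities $\varrho_x=\varrho(x/KN)$. Let $\mathbb Q$ be the law of the exclusion process started from $\nu$ in which, at time $N^2t$, jumps across $(x,x+1)$ to the right and to the left have rates
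\[\tfrac12(1\pm e_x),\qquad e_x=\frac{\tilde\gamma'(t)}{N(1-\rho)}\,\varphi(x/KN).\]
On $[0,N^2T]$, the relative entropy of $\mathbb Q$ with respect to $\P$ is at most $CKN$. Here and below, $C$ does not depend on $K$.

Let $\mathrm{Ent}(t)$ be the entropy, relative to $\nu$, of the law of $\eta_{N^2t}$ under $\mathbb Q$. Its derivative is at most $N^2\E_{\mathbb Q}[\gen_t^*1]$, where $\gen_t^*$ is the adjoint in $L^2(\nu)$ of the driven generator. With $w_x=(\eta(x)-\varrho_x)/(\varrho_x(1-\varrho_x))$ and $\nabla\varrho_x=\varrho_{x+1}-\varrho_x$, we have
\[\gen_t^*1=\sum_x(e_{x-1}-e_x)(\eta(x)-\rho)+\frac12\sum_x\big\{(\nabla\varrho_x-\nabla\varrho_{x-1})w_x-(\nabla\varrho_x)^2w_xw_{x+1}\big\}.\]
After multiplication by $N^2$, the second sum is at most $CN/K$. The first becomes a sum of $O(KN)$ variables of size $O(1/K)$, which are independent and centered under $\nu$. The entropy inequality and Hoeffding's lemma give $\mathrm{Ent}'\le\mathrm{Ent}+CN/K$. Hence $\mathrm{Ent}(t)\le CN/K$ on $[0,T]$. By superadditivity of the entropy and Pinsker's inequality, every function $f$ of two neighboring sites satisfies
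\begin{equation}\label{pinsker}
\frac1N\sum_{|x|\le AN}\big|\E_{\mathbb Q}f(\eta_{N^2t}(x),\eta_{N^2t}(x+1))-\E_\nu f(\eta(0),\eta(1))\big|\le C\|f\|_\infty K^{-1/2}.
\end{equation}

Let $\bar h^N(x,t)=N^{-1}\E_{\mathbb Q}h(\lceil Nx\rceil,N^2t)$. By \eqref{pinsker}, $\bar h^N(x,t)-\bar h^N(0,t)=-\rho x+O(K^{-1/2})+o(1)$ for $|x|\le A$. The instantaneous current across $(x,x+1)$ is
\[\tfrac12(\eta(x)-\eta(x+1))+\tfrac12e_x(\eta(x)-\eta(x+1))^2.\]
Average $\bar h^N(\cdot,t)$ against a smooth probability density supported in $(-1,1)$. Summation by parts and \eqref{pinsker} show that the time derivative of this average is $\rho\tilde\gamma'(t)+O(K^{-1/2})+o(1)$. Therefore
\begin{equation}\label{meanh}
\bar h^N(x,t)=\rho(\tilde\gamma(t)-x)+O(K^{-1/2})+o(1),\qquad|x|\le A,\ t\le T.
\end{equation}

Fix $K$ so that the error is smaller than $\rho\delta/4$ for large $N$. The entropy inequality and Lemma \ref{lem:cross} give, for every $B\ge1$,
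\[|\bar h^N(x,t)-\bar h^N(x,s)|\le CK/B+CB\big(N^{-1}+\sqrt{|t-s|}\big).\]
So a subsequence of $\bar h^N$ converges locally uniformly to some $H_1\in\mathcal C$, and \eqref{meanh} implies \eqref{strict}. The entropy inequality also gives $\lbf\cdot H_1(\pbf)-F_\pbf(\lbf)\le CK$ for all $\pbf$ and $\lbf$. Hence $\Ical(H_1)\le CK$.\qed

\appendix

\section{Calculations}\label{sec:calc}

\subsection{Proof of Lemma \ref{lem:algebra}}\label{app:algebra}
The kernel of $E_j$ is a Gaussian density, so $E_j\in\mathcal A$. Let $y\in\Sigma$, $0\le\vartheta\le1$ and $t\ge0$. Then $\vartheta y+t\in\Sigma$. Since $|y|\le\operatorname{Re}y+2$, we also have
\begin{equation}\label{sigma}
1+\vartheta|y|+t\le3(1+|\vartheta y+t|).
\end{equation}
On each half-line, the convolution of two regular kernels is a sum of terms of the forms
\[y\int_0^1w_1(\vartheta y)\,w_2((1-\vartheta)y)\,d\vartheta,\qquad\int_0^\infty w_1(y+t)\,w_2(t)\,dt.\]
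Both are holomorphic on $\Sigma$ and bounded by $C\|w_1\|\|w_2\|(1+|y|)^{-2}$. This proves the first claim.

In \eqref{dyson}, use the gaps $s_i-s_{i-1}$ as variables, with $s_0=0$. The alternating sum $y$ is the sum of the $r=\lceil m/2\rceil$ gaps with indices $m,m-2,\dots$. Write these gaps as $y$ times a point $\bm\vartheta$ of the unit simplex, and let $\bm t\in\R_+^{m-r}$ be the other gaps. The kernel of \eqref{dyson} at $\pm y$ is
\begin{equation}\label{kernel}
y^{r-1}\iint\prod_{i=1}^mw_i(s_i)\,d\bm\vartheta\,d\bm t,
\end{equation}
and each $s_i$ has the form $\vartheta y+t$. So \eqref{kernel} is holomorphic on $\Sigma$. By \eqref{sigma}, it is bounded by $9^m\prod_i\|w_i\|$ times the value at $|y|$ of the kernel built from $w_i(s)=(1+s)^{-2}$. The latter is at most $(1+|y|)^{-2}$: use $s_m\ge|y|$ and integrate freely over $s_1,\dots,s_{m-1}$. Hence the Dyson series converges in $\mathcal A$ for small $\Omega$, uniformly on a ball.\qed

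\subsection{Proof of \eqref{trace}}\label{app:trace}
We work near $\theta_0$, where the entries of $L_i,R_i$ and the functions $a_j,d_j$ are close in $\Wcal$ to nonzero constants. All of them are entire in $k$, because their kernels have Gaussian decay. Put $\bar a_j=e^{-\Lambda_j}d_j$ and
\[\Jcal[f]=\int_{-\infty}^0\check f(y)\,dy.\]
Then $\Jcal[f]=0$ on $\Wcal^+$, and $\Jcal[f]=f(0)-f(\infty)$ on $\Wcal^-$. For a Schwartz function $f$, $\Jcal[\kappa f]=\check f(0)=\frac1{2\pi}\int f\,dk$.

\emph{Step 1.} By \eqref{det}, $\ell_j=\log a_j+\log\bar a_j$, and $\ell_j$ is a Schwartz function. On $(0,\infty)$, its kernel is that of $\log a_j$. Convolutions of bounded kernels on $\R_+$ vanish at $0$, so expanding the logarithm gives
\begin{equation}\label{ell}
\check\ell_j(0)=\frac{\check a_j(0)}{a_j(\infty)},\qquad\Jcal[\ell_j]=\log\bar a_j(0)+\log a_j(\infty).
\end{equation}
Since $\bar a_j(0)=1-\rho_++\rho_+e^{-\Lambda_j}$, the right sides of \eqref{main} and \eqref{mainlog} agree. At $\lbf=\bm0$ we have $c_n=0$ and $c_{j-1}=E_jc_j$. Thus all $\ell_j$ vanish, and $\Phi=0$.

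\emph{Step 2.} A prime denotes $\partial_\kappa$, and a dot denotes the derivative in a fixed direction of $\lbf$. Define
\[\{f,g\}=\frac{f'\dot g-g'\dot f}{fg}.\]
This bracket is antisymmetric, turns products in either argument into sums, and satisfies $\{f,1-f\}=0$.

Fix $j$ and $i\in\{j-1,j\}$. Write $z=e^{\Lambda_j}$, $a=a_j$, $\bar a=\bar a_j$, $M=R_iG_jL_i$ and $b=M_{21}$. By continuity in $\theta$ we may assume that $b(0)\ne0$, so that the zeros of $b$ are isolated. Let $(l^+,l^-)$ and $(r^-,r^+)$ be the first rows of $L_i$ and $R_i^{-1}$; the superscripts indicate membership of $\Wcal^\pm$. The $(1,1)$ entries of $R_i^{-1}M=G_jL_i$ and $R_i^{-1}=G_jL_iM^{-1}$ give
\[\frac{ar^-}{l^+}+\frac{br^+}{l^+}=1,\qquad\frac{\bar al^+}{r^-}-\frac{bl^-}{zr^-}=1.\]
Apply $\{f,1-f\}=0$ to both relations and add. The result is
\begin{equation}\label{bracket}
\{b,a\bar a\}=\Gamma_i+\Big[\{a,r^+/l^+\}-\{l^+,z\}\Big]+\Big[\{\bar a,l^-/r^-\}-\{\bar a/r^-,z\}\Big],
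\end{equation}
where $\Gamma_i=\{r^-/l^+,r^+/l^-\}$ depends only on $i$. By (S3), $\Gamma_0=\Gamma_n=0$.

The first square bracket in \eqref{bracket} lies in $\Wcal^+$. The second lies in $\Wcal^-$ and vanishes at infinity, so $\Jcal$ maps it to its value at $k=0$. Let
\[q_j=\rho_+/d_j(0),\qquad d_j(0)=\rho_++z(1-\rho_+).\]
At $k=0$ we have $\dot l^-=\dot r^-=0$ and $\dot{\bar a}/\bar a=-q_j\dot\Lambda_j$. The value is therefore $\zeta_i\dot\Lambda_j$, where
\[\zeta_i=\big(q_j\log l^-+(1-q_j)\log r^--\log d_j\big)'(0)=\frac{(R_i')_{21}(0)-z(1-\rho_+)(L_i')_{22}(0)}{d_j(0)}.\]
Here we used $l^-=(L_i)_{12}$, $r^-=(R_i)_{22}$ and $d_j=(R_i)_{21}(L_i)_{12}+z(R_i)_{22}(L_i)_{22}$.

\emph{Step 3.} By \eqref{jost}, $R_i'(0)=V_+^{-1}\int_0^\infty(P_i-P_+)\,dy$. Put
\[Y=\int_0^\infty(P_j-P_{j-1})\,dy-\xi_jP_+,\qquad\text{so that}\quad\tr Y=-\xi_j,\quad Y_{22}=\mu_j-\mu_{j-1}.\]
Then $(R_j-R_{j-1})'(0)=V_+^{-1}Y+\xi_j\sigma V_+^{-1}$. Differentiating (S2) at $\kappa=0$ gives $(M_j-\widetilde M_j)'(0)=\xi_j[\sigma,V_+^{-1}G_jV_-]$, and hence
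\[(L_j-L_{j-1})'(0)=-G_j^{-1}YG_jV_--\xi_jV_-\sigma.\]
The two entries that we need are
\[(R_j-R_{j-1})'_{21}(0)=-\rho_+Y_{11}+(1-\rho_+)Y_{21},\qquad(L_j-L_{j-1})'_{22}(0)=Y_{21}/z-Y_{22}.\]
It follows that $\zeta_j-\zeta_{j-1}=\mu_j-\mu_{j-1}+q_j\xi_j$.

\emph{Step 4.} Subtract \eqref{bracket} for $i=j-1$ from \eqref{bracket} for $i=j$. By \eqref{entries}, the left side becomes $\{E_j,a\bar a\}=(\tau_j\kappa-\xi_j)\dot\ell_j$. Applying $\Jcal$ and using \eqref{ell}, we find
\[\Big(\tau_j\frac{\check a_j(0)}{a_j(\infty)}-\xi_j\log a_j(\infty)\Big)^{\displaystyle\cdot}+q_j\xi_j\dot\Lambda_j=\Jcal[\Gamma_j-\Gamma_{j-1}]+(\mu_j-\mu_{j-1}+q_j\xi_j)\dot\Lambda_j.\]
Summing over $j$ gives $\dot\Phi=\sum_j(\mu_j-\mu_{j-1})\dot\Lambda_j=\sum_j(\mu_j-\mu_0)\dot\lambda_j$, which is \eqref{trace}.\qed

\subsection{Proof of Remark \ref{rem:void}}\label{app:void}
Let $\rho_\pm=\rho$ and $A>0$. Choose a profile with values in $[0,\rho]$ and Lipschitz square root, equal to $0$ on $[-A-1,A+1]$ and to $\rho$ outside $[-A-2,A+2]$. Let $g\ge0$ be such that $g^2$ is the density of the corresponding product measure, at scale $N$, with respect to the equilibrium measure. Then $\|g\|_\infty\le e^{CN}$, and the Dirichlet form of $g$ is at most $C/N$.

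The semigroup killed when a particle enters $[-AN,AN]$ is self-adjoint and preserves positivity. By the spectral theorem and Jensen's inequality, the probability of survival up to time $N^2T$ is at least $\|g\|_\infty^{-2}e^{-CNT}$. On this event $h$ vanishes on $[-AN,AN]\times[0,N^2T]$. By the upper bound in Lemma \ref{lem:height}, some $H$ with $\Ical(H)<\infty$ vanishes on $[-A/2,A/2]\times[0,T]$. By \eqref{contraction}, $\Ical_{tag}(\gamma)\le\Ical(H)$ whenever $\sup|\gamma|\le A/2$.\qed

\end{document}
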